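\documentclass[11pt]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\val}{\operatorname{val}}

\begin{document}

\title[Heaviness, superheaviness and the ideal-valued quasi-measure]
{A characterization of heaviness and superheaviness by the ideal-valued quasi-measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
For a compact subset $K$ of a closed symplectic manifold, we describe the quantum cohomology ideal-valued quasi-measure of $K$ by spectral invariants. It follows that $K$ is heavy if and only if it is SH-heavy, as conjectured by Dickstein--Ganor--Polterovich--Zapolsky, and that $K$ is superheavy if and only if it is SH-full. A six-dimensional example shows that the vanishing criterion of Mak--Sun--Varolgunes does not extend from idempotents to arbitrary classes.
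\end{abstract}

\tableofcontents

\section{Introduction}

Let $(M,\omega)$ be a closed symplectic manifold and $K\subset M$ a compact subset. Floer theory measures the rigidity of $K$ in two ways. The first uses the spectral invariants $c(a;H)$ of classes $a\in QH(M;\Lambda)$. It leads to the $e$-heavy and $e$-superheavy sets of Entov--Polterovich \cite{EP09}, where $e$ is a non-zero idempotent. The second uses Varolgunes' relative symplectic cohomology \cite{Var} and the algebra map
$$PSS_K:QH(M;\Lambda)\to SH_M(K;\Lambda).$$
It leads to the following notions. Throughout, $e$ is dropped from the terminology when $e=1$.

\begin{definition}[\cite{DGPZ,TV,MSV}]\label{d:tau}
The ideal-valued quasi-measure of $K$ is
$$\tau(K):=\bigcap_{U\supset K\text{ open}}\ker PSS_{M-U}.$$
The set $K$ is SH-heavy if $\tau(K)\neq0$. It is SH-$e$-full if $PSS_L(e)=0$ for every compact $L$ disjoint from $K$, that is, if $e\in\tau(K)$.
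\end{definition}

Mak, Sun and Varolgunes compared the two approaches.

\begin{theorem}[Theorem 1.7 and Section 3 of \cite{MSV}]\label{t:MSV}
For a compact subset $K$ of $M$:
\begin{enumerate}
\item $K$ is $e$-heavy if and only if $PSS_K(e)\neq0$.
\item If $K$ is SH-heavy, then it is heavy.
\item If $K$ is $e$-superheavy, then it is SH-$e$-full.
\end{enumerate}
\end{theorem}

The converse of (2) is the remaining half of Conjecture 1.52 of \cite{DGPZ}. It was known under an index boundedness hypothesis \cite{DGPZ}; see also \cite{Sun}. The converse of (3) is proved in \cite[Theorem 1.13]{MSV} for $e=1$, assuming that $c_1$ vanishes on $\pi_2(M)$ and that certain boundary depths are finite. That paper considers it plausible that the converse fails in general, and the recent work of Jo--Kang \cite{JK} leaves the question open.

We prove both converses with no extra hypothesis, by computing $\tau(K)$. Put
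$$c(a;\chi_K):=\sup\{c(a;H)\mid H\le0\text{ on }K\},$$
and let $\perp$ denote the annihilator for the Poincar\'e pairing.

\begin{theorem}\label{t:main}
Let $K$ be a compact subset of a closed symplectic manifold $M$, and let $e\in QH(M;\Lambda)$ be a non-zero idempotent.
\begin{enumerate}[label=(\Alph*)]
\item (Corollary \ref{c:heavy}) $K$ is $e$-heavy if and only if $e*\tau(K)\neq0$. In particular, $K$ is heavy if and only if it is SH-heavy.
\item (Corollary \ref{c:superheavy}) $K$ is $e$-superheavy if and only if it is SH-$e$-full, if and only if it meets every compact $e$-heavy set.
\item (Theorem \ref{t:tau}) A class $a$ lies in $\tau(K)$ if and only if for every compact neighborhood $K'$ of $K$ there is a constant $C$ such that
$$c(a;H)\ge\min_{K'\times S^1}H-C\quad\text{for all }H.$$
It lies in $\tau(K)^\perp$ if and only if $c(a;\chi_{K'})=\infty$ for some compact neighborhood $K'$ of $K$.
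\end{enumerate}
\end{theorem}

One would like to go a step further. Theorem \ref{t:MSV}(1) says that $PSS_K(a)=0$ if and only if $c(a;\chi_K)=\infty$, provided that $a$ is an idempotent. The ideal $\tau(M-K)$ consists of the classes that vanish on a neighborhood of $K$. So by part (C), the same statement for all classes would give the duality $\tau(M-K)=\tau(K)^\perp$, whose analogue in ordinary cohomology is true. Our second result is that this fails, even if one is allowed to shrink the set.

\begin{theorem}\label{t:counter}
There are a closed symplectic $6$-manifold $M$, a class $a\in H^1(M;\QQ)$, a compact set $K\subset M$ and a compact neighborhood $K'$ of $K$ such that
$$c(a;\chi_{K'})=\infty\quad\text{and}\quad PSS_K(a)\neq0.$$
In particular $\tau(M-K)\neq\tau(K)^\perp$, and $PSS_K(a)$ is a non-zero class whose image in reduced symplectic cohomology is zero.
\end{theorem}

We give two applications. The first is an analogue, for compact sets in closed manifolds, of the results of Benedetti--Kang and Mailhot on the spectral diameter of a Liouville domain; see \cite{Mai}.

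\begin{corollary}\label{c:bounded}
A compact set $K$ is not $e$-heavy if and only if it has an open neighborhood $U$ such that $c(e;\cdot)$ is bounded on the Hamiltonians supported in $U$.
\end{corollary}

\begin{proof}
If $K$ is not $e$-heavy, then neither is some compact neighborhood $L$ (Lemma \ref{l:heavy}), so $PSS_L(e)=0$. By Proposition \ref{p:bound}, $c(e;\cdot)$ is bounded below on the Hamiltonians supported in the interior of $L$. It is then bounded above, since $c(e;H)+c(e;\bar H)\le c(e;0)$. If $K$ is $e$-heavy, then $c(e;-n\rho)\le-n$ for every cutoff function $\rho$ equal to $1$ on $K$.
\end{proof}

The second says that the heavy sets determine the homogenized spectral invariant $\mu(e;\cdot)$. For related formulas and inequalities for disjointly supported Hamiltonians on special manifolds, see \cite{HLS,T}.

\begin{corollary}
For every continuous $H:M\to\RR$,
$$\mu(e;H)=\min\{s\mid\{H\le s\}\text{ is $e$-heavy}\}.$$
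If $F$ and $G$ Poisson commute, then $\mu(e;\min(F,G))=\min(\mu(e;F),\mu(e;G))$. Moreover, the partial symplectic quasi-state $\zeta(H)=-\mu(e;-H)$ is simple in the sense of Kawasaki--Orita \cite{KO}. Hence its pseudoheavy sets are heavy.
\end{corollary}

\begin{proof}
The minimum $s_0$ exists by Lemma \ref{l:heavy}, and $\mu(e;H)\le s_0$ by the definition of heaviness. If $s<s_0$, then $\{H\ge s\}$ meets every $e$-heavy set. By part (B) it is $e$-superheavy, so $\mu(e;H)\ge s$.

If $s<\min(\mu(e;F),\mu(e;G))$, then $e$ lies in $\tau(\{F>s\})$ and in $\tau(\{G>s\})$. By Theorem \ref{t:DGPZ} it lies in $\tau(\{\min(F,G)>s\})$, so $\mu(e;\min(F,G))>s$. The opposite inequality is monotonicity.

Simplicity means that $\inf\{\zeta(f)\mid0\le f\le1,\ f|_K=1\}$ is $0$ or $1$ for each compact $K$. It is $1$ if $K$ is $e$-heavy, and it is $0$ otherwise by Corollary \ref{c:bounded}. The last claim is \cite[Proposition 1.9]{KO}.
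\end{proof}

For genuine quasi-states, simplicity already follows from the dispersion-freeness proved in \cite{MSV}.

\section{Preliminary}

We use the conventions of \cite{MSV}, and as there, the method used to achieve transversality plays no role. Let $\Lambda$ be the Novikov field over $\QQ$, with variable $T$, valuation ring $\Lambda_{\ge0}$ and maximal ideal $\Lambda_{>0}$. The Poincar\'e pairing $\langle a,b\rangle=\int_Ma*b$ on $QH(M;\Lambda)$ is non-degenerate and satisfies $\langle a*b,b'\rangle=\langle a,b*b'\rangle$. We only take annihilators of $\ZZ/2$-graded subspaces, so left and right annihilators agree. For a Hamiltonian $H:M\times S^1\to\RR$, an inequality ``on $X$'' means on $X\times S^1$.

\subsection{Spectral invariants}

For non-degenerate $H$, let $CF(H)$ be the Floer complex over $\Lambda_{\ge0}$. It is freely generated by the contractible one-periodic orbits, which we simply call orbits. Write $HF(H)$ for its cohomology and $HF_\lambda(H)$ for that of $CF(H)/T^\lambda$. A class of $HF(H)$ vanishes in $HF_\lambda(H)$ exactly when it is divisible by $T^\lambda$.

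For $H\le H'$ there is a continuation map $CF(H)\to CF(H')$, canonical and functorial on cohomology. A solution $u$ for a monotone homotopy $H_s$ has weight $T^{E_{top}(u)}$, where
\begin{equation}\label{eq:energy}
E_{top}(u)=\int|\partial_su|^2+\int(\partial_sH_s)(u).
\end{equation}
Under the identification $CF(H+\lambda)=CF(H)$, continuation from $H$ to $H+\lambda$ is multiplication by $T^\lambda$.

The PSS isomorphisms $QH(M;\Lambda)\to HF(H)\otimes\Lambda$ commute with continuation. A \emph{lift} of $a$ is a class in $HF(H)$ that corresponds to $a$ after tensoring with $\Lambda$. Then
$$c(a;H)=\max\{r\mid T^{-r}a\text{ has a lift in }HF(H)\},\qquad c(0;H)=\infty.$$
Thus $e^{-c(\cdot;H)}$ is a non-Archimedean norm on $QH(M;\Lambda)$. The invariant is monotone in $H$ and satisfies $c(a;H+\lambda)=c(a;H)+\lambda$, so it extends to continuous $H$. We have $c(a*b;H\#H')\ge c(a;H)+c(b;H')$, and we write $\bar H$ for the Hamiltonian generating the inverse flow. For autonomous $H$, the Poincar\'e duality formula \cite[Lemma 2.2]{EP03} becomes, after rescaling $a$,
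\begin{equation}\label{eq:PD}
c(b;-H)=\inf\{\val\langle a,b\rangle-c(a;H)\mid\langle a,b\rangle\neq0\}.
\end{equation}

The next two statements come from Varolgunes' analysis of zero energy solutions \cite[Section 4.1]{Var}. We include the argument in the form needed here.

\begin{lemma}\label{l:zero}
Let $H\le H'$ be non-degenerate, and let $H'-H$ vanish to infinite order on its zero set. Modulo $\Lambda_{>0}$, the continuation map fixes each orbit along which $H=H'$ and kills all other orbits.
\end{lemma}

\begin{proof}
By \eqref{eq:energy}, a solution of zero energy is an $s$-independent orbit along which $H=H'$. The linearized flows of $H$ and $H'$ agree along it, so this solution is regular and contributes $1$.
\end{proof}

\begin{lemma}\label{l:square}
Let $A_1,A_2\ge0$ be functions with disjoint supports, each vanishing to infinite order on its zero set. Suppose that the four Hamiltonians $F_{ij}=F_{00}+iA_1+jA_2$, $i,j\in\{0,1\}$, are non-degenerate and that none of their orbits meets both supports. Then the sequence
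$$HF(F_{00})\to HF(F_{10})\oplus HF(F_{01})\to HF(F_{11}),$$
given by the two continuation maps followed by the difference of the other two, is exact.
\end{lemma}

\begin{proof}
It suffices to show that the total complex of the homotopy commutative square of continuation maps is contractible. Modulo $\Lambda_{>0}$ only $s$-independent solutions contribute, so this complex splits as a direct sum over loops. Each loop that occurs lies in $\{A_1=0\}$ or in $\{A_2=0\}$. By Lemma \ref{l:zero}, two parallel edges of the square are isomorphisms on its summand, which is therefore contractible. Lift a contraction to a map $h$ over $\Lambda_{\ge0}$. Then $dh+hd$ is the identity modulo $\Lambda_{>0}$. So it is invertible and null-homotopic.
\end{proof}

\subsection{Heaviness and superheaviness}

For autonomous $H$, put $\mu(e;H)=\lim c(e;nH)/n$. The triangle inequality gives $c(e;H)\le\mu(e;H)$. A compact set $K$ is \emph{$e$-heavy} if $\mu(e;H)\le\max_KH$ for all $H$, and \emph{$e$-superheavy} if $\mu(e;H)\ge\min_KH$ for all $H$.

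\begin{lemma}[cf.\ \cite{MSV}]\label{l:heavy}
$K$ is $e$-heavy if and only if $c(e;\chi_K)<\infty$. If $K$ is not $e$-heavy, then neither is some compact neighborhood of $K$.
\end{lemma}

\begin{proof}
By monotonicity, $c(e;\chi_K)$ can be computed with autonomous functions. So it is at most $0$ if $K$ is $e$-heavy. Otherwise there is an $H$ with $\max_KH<0<\mu(e;H)$. Then $c(e;nH)\to\infty$, and the neighborhood $\{H\le0\}$ is not $e$-heavy.
\end{proof}

\subsection{Relative symplectic cohomology}

The complex $SC_M(K)$ is the $T$-adically completed telescope of the complexes $CF(H_n)$, where $H_n$ is an increasing cofinal sequence of Hamiltonians that are negative on $K$. Its cohomology is $SH_M(K;\Lambda_{\ge0})$, and $SH_M(K;\Lambda)=SH_M(K;\Lambda_{\ge0})\otimes\Lambda$. For $H<0$ on $K$ there are maps $\kappa_H:HF(H)\to SH_M(K;\Lambda_{\ge0})$. They commute with continuation, and over $\Lambda$ they send a lift of $a$ to $PSS_K(a)$. The maps $PSS_K$ commute with restriction to smaller sets.

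The cohomology of $SC_M(K)/T^\lambda$ is the direct limit of the groups $HF_\lambda(H)$ over all $H$ that are negative on $K$. This has the following consequence.

\begin{lemma}\label{l:divisible}
Let $H_0<0$ on $K$ and $\kappa_{H_0}(x)=0$. For every $\lambda$ there is an $H_1\ge H_0$, negative on $K$, such that the image of $x$ in $HF(H_1)$ is divisible by $T^\lambda$. In particular, $PSS_K(a)=0$ implies $c(a;\chi_K)=\infty$.\qed
\end{lemma}

\subsection{Symplectic ideal-valued quasi-measures}

For open $U$, the ideal $\tau(U)$ is the union of the ideals $\tau(K)$ over compact $K\subset U$. Equivalently, $a\in\tau(U)$ if and only if $PSS_{K'}(a)=0$ for some compact neighborhood $K'$ of $M-U$.

\begin{theorem}[Main theorem of \cite{DGPZ}]\label{t:DGPZ}
We have $\tau(\emptyset)=0$, and $\tau(U\cup U')=\tau(U)+\tau(U')$ for disjoint open sets. If $U$ and $U'$ are disjoint, or are preimages of open sets under the same involutive map, then $\tau(U)*\tau(U')\subset\tau(U\cap U')$.
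\end{theorem}

If $c_1$ vanishes on $\pi_2(M)$, one may also complete the telescope degree by degree. The proofs in Section \ref{s:proof} apply unchanged to that version, so by Theorem \ref{t:tau} both versions give the same $\tau$.

\section{Proof of results}\label{s:proof}

\subsection{An algebraic lemma}

A finitely presented $\Lambda_{\ge0}$-module is a finite direct sum of copies of $\Lambda_{\ge0}$ and of modules $\Lambda_{\ge0}/T^{r_i}$. Such modules are closed under kernels, images and cokernels, so $HF(H)$ is one. A torsion one has a length $\ell=\sum r_i$. The length is additive in short exact sequences, and $T^\ell$ kills the module. The next lemma is a Mittag-Leffler statement in the spirit of almost ring theory \cite{GR}.

\begin{lemma}\label{l:ML}
Let $E_0\leftarrow E_1\leftarrow\cdots$ be maps of finitely presented $\Lambda_{\ge0}$-modules that become isomorphisms over $\Lambda$. If $a\in E_0\otimes\Lambda$ has a lift to every $E_n$, then $Ta$ has a compatible system of lifts.
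\end{lemma}

\begin{proof}
For $N\ge n$, let $J_{n,N}\subset E_n$ be the image of the torsion submodule of $E_N$. These modules decrease with $N$, so their lengths converge. Put $\epsilon_n=2^{-n-1}$. We can then choose $N_0<N_1<\cdots$ with $N_n\ge n$ and
$$T^{\epsilon_n}J_{n,N_n}\subset J_{n,N}\quad\text{for all }N\ge N_n.$$

We construct lifts $z_n\in E_{N_n}$ of $T^{\epsilon_0+\dots+\epsilon_{n-1}}a$ such that $z_{n+1}$ and $T^{\epsilon_n}z_n$ have the same image in $E_n$. Let $z_0$ be any lift of $a$. Given $z_n$, let $z\in E_{N_{n+1}}$ be a lift of the same element. The images of $z$ and $z_n$ in $E_n$ differ by an element of $J_{n,N_n}$. So $T^{\epsilon_n}$ times this difference is the image of a torsion element $y\in E_{N_{n+1}}$. Set $z_{n+1}=T^{\epsilon_n}z-y$.

The images of $T^{\epsilon_n+\epsilon_{n+1}+\cdots}z_n$ in $E_n$ are compatible, and they lift $Ta$.
\end{proof}

\subsection{Carriers of a class}

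\begin{definition}
A class $a$ is carried by a compact set $X$ if there is a constant $C$ with $c(a;H)\ge\min_{X\times S^1}H-C$ for all $H$. Let $B(X)$ be the space of such classes, and put $N(X)=\{a\mid c(a;\chi_X)=\infty\}$.
\end{definition}

The next two propositions show that vanishing on a set is almost the same as being carried by its complement.

\begin{proposition}\label{p:bound}
If $L$ is compact and $PSS_L(a)=0$, then $a$ is carried by $X=\overline{M-L}$.
\end{proposition}

\begin{proof}
Fix a non-degenerate $H_0<0$. For large $C$, the class $T^Ca$ has a lift $x\in HF(H_0)$ with $\kappa_{H_0}(x)=0$ in $SH_M(L;\Lambda_{\ge0})$. By the shift property, it suffices to prove $c(a;H)\ge-C-1$ whenever $H>0$ on $X$.

Choose $A_1\ge0$, supported in the interior of $L$, with $H\ge-A_1$. Put $\lambda=\max A_1$. Take $H_1$ from Lemma \ref{l:divisible} for this $\lambda$, and choose $A_2\ge0$ that vanishes on $L$ and satisfies $A_2\ge H_1$. The supports of $A_1$ and $A_2$ are disjoint. We may take both functions to vanish to infinite order on their zero sets.

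Let $\epsilon:M\times S^1\to(0,1)$ be a generic $C^1$-small function, and put
$$F_{00}=\epsilon-A_1,\quad F_{10}=\epsilon,\quad F_{01}=\epsilon-A_1+A_2,\quad F_{11}=\epsilon+A_2.$$
All four are non-degenerate. Between the two supports their vector fields equal that of $\epsilon$, which is too short for an orbit to cross. So Lemma \ref{l:square} applies.

Let $x'\in HF(F_{10})$ be the image of $x$. Since $F_{11}\ge H_1$, the image of $x'$ in $HF(F_{11})$ is divisible by $T^\lambda$. In other words, it comes from $HF(F_{11}-\lambda)$. As $F_{11}-\lambda\le F_{01}$, it also comes from $HF(F_{01})$. By exactness, $x'$ comes from $HF(F_{00})$. Hence $c(a;F_{00})\ge-C$, and $H\ge F_{00}-1$ finishes the proof.
\end{proof}

\begin{proposition}\label{p:vanish}
If $a$ is carried by $X$, then $PSS_L(a)=0$ for every compact $L$ disjoint from $X$.
\end{proposition}

\begin{proof}
Let $\rho:M\to[0,1]$ be $0$ on $X$ and $1$ on $L$. Choose non-degenerate Hamiltonians $F_0\ge F_1\ge\cdots$ with $-n\rho-1<F_n<-n\rho$. Since $F_n>-1$ on $X$, we may rescale $a$ so that it has a lift to every $HF(F_n)$. Lemma \ref{l:ML} gives lifts $x_n\in HF(F_n)$ of $Ta$ such that $x_{n+1}$ continues to $x_n$.

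The Hamiltonian $F_n+n$ is negative on $L$. Identify $CF(F_n+n)$ with $CF(F_n)$, and put $z_n=\kappa_{F_n+n}(x_n)\in SH_M(L;\Lambda_{\ge0})$. Continuing from $F_{n+1}+n$ to $F_n+n$ and to $F_{n+1}+n+1$ gives
$$z_n=\kappa_{F_{n+1}+n}(x_{n+1})=Tz_{n+1}.$$
Choose cocycles $\zeta_n\in SC_M(L)$ representing $z_n$, and cochains $\eta_n$ with $\zeta_n=T\zeta_{n+1}+d\eta_n$. The complex is complete, so $\zeta_0=d\sum_nT^n\eta_n$. Thus $z_0=0$, and $PSS_L(Ta)=0$.
\end{proof}

The primitive above is a telescoping sum, as in \cite[Proposition 3.13]{MSV}. Lemma \ref{l:ML} replaces the bound on boundary depth that is assumed there.

\begin{lemma}\label{l:dual}
Let $\rho\ge0$ be a smooth function with zero set $X$. Then $b\in B(X)$ if and only if $c(b;-n\rho)$ is bounded below. Moreover $B(X)=N(X)^\perp$.
\end{lemma}

\begin{proof}
If $H\ge0$ on $X$ and $\epsilon>0$, then $H\ge-n\rho-\epsilon$ for large $n$. This proves the first claim, and in the same way $c(a;\chi_X)=\sup_nc(a;n\rho)$. By \eqref{eq:PD},
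$$\inf_nc(b;-n\rho)=\inf\{\val\langle a,b\rangle-c(a;\chi_X)\mid\langle a,b\rangle\neq0\}.$$
The function $e^{-c(\cdot;\chi_X)}$ is a seminorm with kernel $N(X)$. So $b\in B(X)$ exactly when the functional $\langle\cdot,b\rangle$ is bounded for this seminorm. On a finite-dimensional normed space over a complete valued field, every functional is bounded. Hence $b\in B(X)$ exactly when $\langle\cdot,b\rangle$ vanishes on $N(X)$.
\end{proof}

\begin{theorem}\label{t:tau}
With $K'$ running over the compact neighborhoods of $K$,
$$\tau(K)=\bigcap_{K'}B(K')\quad\text{and}\quad\tau(K)^\perp=\bigcup_{K'}N(K').$$
\end{theorem}

\begin{proof}
Let $a\in\tau(K)$, and let $U$ be the interior of $K'$. Proposition \ref{p:bound} for $L=M-U$ gives $a\in B(\bar U)\subset B(K')$. Conversely, every open $U\supset K$ contains some $K'$, and $B(K')\subset\ker PSS_{M-U}$ by Proposition \ref{p:vanish}. This proves the first formula. The union in the second is directed, so it is a subspace. By Lemma \ref{l:dual} its annihilator is $\tau(K)$.
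\end{proof}

\subsection{Heaviness}

\begin{corollary}\label{c:heavy}
$K$ is $e$-heavy if and only if $e*\tau(K)\neq0$.
\end{corollary}

\begin{proof}
Since $\tau(K)$ is an ideal and $\langle e*b,b'\rangle=\langle e,b*b'\rangle$, we have $e*\tau(K)=0$ if and only if $e\in\tau(K)^\perp$. By Theorem \ref{t:tau}, this means that $c(e;\chi_{K'})=\infty$ for some compact neighborhood $K'$. By Lemma \ref{l:heavy}, this means that $K$ is not $e$-heavy.
\end{proof}

\subsection{Superheaviness}

\begin{corollary}\label{c:superheavy}
$K$ is $e$-superheavy if and only if it is SH-$e$-full, if and only if it meets every compact $e$-heavy set.
\end{corollary}

\begin{proof}
By Theorem \ref{t:MSV}, the last two conditions are equivalent and follow from the first. Suppose that $e\in\tau(K)$. For each compact neighborhood $K'$ we have $c(e;nH)\ge n\min_{K'}H-C$, with $C$ independent of $n$. So $\mu(e;H)\ge\min_{K'}H$. Now shrink $K'$ to $K$.
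\end{proof}

\begin{remark}
The implication from SH-full to superheavy rests only on Proposition \ref{p:bound}. That proof works over any commutative ground ring for which Floer theory on $M$ is defined, for instance over $\ZZ$ when $M$ is monotone.
\end{remark}

\section{Classes that are not idempotent}

We now prove Theorem \ref{t:counter}. The example is modelled on Runge approximation. On an annulus with coordinate $w$, the functions $w^k$ equal $1$ at the point $w=1$ and tend to $0$ on a subannulus where $|w|<1$. Yet no holomorphic function is $1$ at the point and exactly $0$ on the subannulus. Below, the annulus is a neck with a circle action, the point is a Lagrangian sphere, and $w$ is a local version of Seidel's element \cite{Sei}. This picture is only motivation and is not used in the proofs.

All manifolds in this section have $c_1=0$ over $\QQ$. So Floer complexes are $\ZZ$-graded, with $\deg T=0$, and can be defined by classical transversality \cite{HS}. A critical point of a $C^2$-small Morse function has degree equal to its Morse index.

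\subsection{A manifold with a neck}

\begin{lemma}
There are a closed connected symplectic $6$-manifold $P$ with $c_1(P)=0$ over $\QQ$, a function $\Phi:P\to\RR$ and a number $R_0>0$ with the following properties.
\begin{enumerate}
\item On the neck $\{|\Phi|\le R_0\}$, the function $\Phi$ generates a free action $\psi^t$ of $\RR/\ZZ$.
\item The level $Y=\Phi^{-1}(0)$ is connected and simply connected.
\item $Y$ contains an invariant Lagrangian $L\cong S^3$, on which $\psi^t$ is the Hopf action.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q=(\mathbb{CP}^1)^3$, with hyperplane classes $h_1,h_2,h_3$ and the product K\"ahler form in the class $h=h_1+h_2+h_3$. The involution $\iota(x,y,z)=(\bar y,\bar x,\bar z)$ is anti-symplectic, with fixed locus $S^2\times\mathbb{RP}^1$. The $\iota$-real form $(x_0y_0+x_1y_1)^2(z_0^2-z_1^2)$ vanishes transversally on this locus, along two spheres. A generic small $\iota$-real perturbation of it defines a smooth K3 surface $Z\subset Q$. The fixed locus of $\iota$ in $Z$ contains a Lagrangian sphere $S$, on which $h_1,h_2,h_3$ have degrees $1,-1,0$.

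Put $d_1=h_1$ and $d_2=3h_1+4h_2+4h_3$. Let $Q_i$ be the blow-up of $Q$ along a smooth curve in $Z$ of class $d_i|_Z$, with exceptional divisor $E_i$. The proper transform of $Z$ is an anticanonical divisor isomorphic to $Z$. Its normal bundle has class $2h-d_i$. This is $\eta:=h_1+2h_2+2h_3$ for $i=1$, and $-\eta$ for $i=2$. For small $\epsilon>0$ the class $h+\epsilon(d_i-E_i)$ is K\"ahler on $Q_i$, and it restricts to $h$ on $Z$. By Moser's theorem both copies of $Z$ are symplectomorphic to the original one, by maps isotopic to the identity.

Let $P$ be the symplectic sum of $Q_1$ and $Q_2$ along $Z$ \cite{Gom}. It contains a separating neck with a free Hamiltonian circle action, whose reduced space at level $0$ is $Z$, with Euler class $\pm\eta$. Extend the moment map $\Phi$ so that $|\Phi|>R_0$ off the neck. Since $\eta(S)=-1$ and $Z$ is simply connected, $Y$ is simply connected and the preimage $L$ of $S$ is the Hopf bundle. Finally, $c_1$ vanishes on both sets $Q_i-Z$ and $H^1(Y;\QQ)=0$. So $c_1(P)=0$ by Mayer--Vietoris.
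\end{proof}

We record three facts about $L$.

First, $L$ is heavy. Its Maslov class vanishes and its cohomology lies in degrees $0$ and $3$. So for degree reasons it is unobstructed and has non-zero Floer cohomology. Such Lagrangians are heavy by \cite[Theorem 1.6]{FOOO}.

Second, an orbit of $\psi^t$ in $L$ bounds a disk in $L$, and $d\psi^t$ preserves $TL$. So the loop $\psi^t$ has Maslov index $0$. Composing a flow on the neck with a power of this loop therefore preserves the degrees of its orbits.

Third, give $L$ the round metric whose great circles have length $1$. Identify a neighborhood of $L$ equivariantly with a disk bundle in $T^*L$, and let $|p|$ be the fiberwise norm. Then $|p|$ Poisson commutes with $\Phi$, and $|\Phi|\le|p|$.

\subsection{Raising a Hamiltonian}

We need to discard the orbits that lie outside a given region. Arguments of this kind are common in the subject; see for instance \cite{TV}. We use the following version.

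\begin{lemma}\label{l:raise}
Let $H$ be non-degenerate and $\gamma\ge0$. Suppose that the Hamiltonians $H+\sigma\gamma$, $0\le\sigma\le1$, all have the same orbits, and that near each orbit $\gamma$ is constant, equal to $0$ or to $\delta>0$. Suppose that $l$ orbits of degree $j$ lie in $\{\gamma=0\}$. Then there is a composition $\phi:CF(H)\to CF(H+\gamma)$ of continuation maps such that $\bigwedge^{l+1}\phi$ is divisible by $T^\delta$ on $\bigwedge^{l+1}CF^j(H)$.
\end{lemma}

\begin{proof}
Pass from $H$ to $H+\gamma$ in $n$ equal steps. Use linear homotopies, and almost complex structures close to a fixed one. Consider a solution for one step that starts at an orbit in $\{\gamma=\delta\}$, and suppose that $E_{top}<\delta/n$. By \eqref{eq:energy} its geometric energy is less than $\delta/n$. If $n$ is large, Gromov compactness keeps the solution in the neighborhood of that orbit on which $\gamma=\delta$. Then the second term of \eqref{eq:energy} equals $\delta/n$, a contradiction.

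So in degree $j$, all but $l$ columns of the matrix of each step are divisible by $T^{\delta/n}$. Hence so is its $(l+1)$-st exterior power. Now compose the $n$ steps.
\end{proof}

A \emph{collar} is a region $\{\alpha_0\le\varrho\le\beta_0\}$ with $\alpha_0>0$, where either $\varrho=|\Phi-b|$ on the neck, for a constant $b$, or $\varrho=|p|$ near $L$. It separates $P$ into the inside $\{\varrho\le\alpha_0\}$ and the outside. In both cases $\varrho$ generates a free $\RR/\ZZ$-action on the collar. We put $j=1$ in the first case and $j=0$ in the second.

\begin{lemma}\label{l:collar}
Let $H_0$ be non-degenerate. Suppose that on a collar it equals $k\Phi+\nu\varrho$ up to a locally constant function, where $k\in\ZZ$ and $0<\nu<1/2$. Let $l$ be the number of its orbits of degree $j$ on the inside. Then there are $\delta>0$, non-degenerate Hamiltonians $H_0\le H_1\le\cdots$, and compositions of continuation maps $\phi_i:CF(H_i)\to CF(H_{i+1})$ such that:
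\begin{enumerate}
\item $H_i=H_0$ on the inside, and $H_i\to\infty$ uniformly on the outside;
\item modulo $\Lambda_{>0}$, each $\phi_i$ preserves the coefficient of every inside orbit;
\item for even $i$, the map $\bigwedge^{l+1}\phi_i$ is divisible by $T^\delta$ on $\bigwedge^{l+1}CF^j(H_i)$;
\item if $\varrho=|\Phi-b|$, every orbit of $H_i$ in the collar has non-negative degree.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\alpha_0<\alpha_1<\cdots$ and $\beta_0>\beta_1>\cdots$ with $\beta_i-\alpha_i\ge2\delta>0$. Let $\gamma_i$ be a function of $\varrho$ that vanishes for $\varrho\le\alpha_i$ and is constant for $\varrho\ge\beta_i$ and on the outside. We require that $\gamma_i'=1/2$ on $[\alpha_{i+1},\beta_{i+1}]$, that $\gamma_i''>0$ on $(\alpha_i,\alpha_{i+1})$, and that $\gamma_i''<0$ on $(\beta_{i+1},\beta_i)$. Then $\gamma_i\ge\delta$ on the outside.

Inductively, $H_i$ has slope $\nu+i/2$ in $\varrho$ on $[\alpha_i,\beta_i]$. The orbits of a Hamiltonian $k\Phi+g(\varrho)$ fill the levels where $g'\in\ZZ$. For even $i$ no integer slope is crossed, and we put $H_{i+1}=H_i+\gamma_i$. For odd $i$, the Hamiltonian $H_i+\gamma_i$ has new Morse--Bott families of orbits on two levels of $\varrho$. One is convex ($g''>0$) and one is concave, and $\gamma_i>0$ on both. We obtain $H_{i+1}\ge H_i$ by the usual small perturbation near these levels, using a Morse function on each of them (cf.\ \cite{CFHW}). This gives (1), and Lemma \ref{l:zero} gives (2).

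To find the degrees, remove the term $k\Phi$ by composing with $\psi^{-kt}$. Suppose first that $\varrho=|\Phi-b|$. Composing with a further power of $\psi^t$ turns each component of a family into a Morse--Bott minimum or maximum along a copy of $Y$. So the degrees are the Morse indices on $Y$ in the convex case, and those plus one in the concave case. This gives (4). Since $Y$ is a simply connected $5$-manifold, we can use a Morse function with no critical point of index $1$ \cite[Theorem 8.1]{Mil}. Then convex levels produce no orbit of degree $1$.

Suppose now that $\varrho=|p|$. A convex level of slope $n\ge1$ is the family $S^2\times S^3$ of $n$-fold great circles, which have Morse index $4n-2$. The degree of an orbit is $3$ minus the Morse index of the perturbed geodesic \cite{Ab}. With a perfect Morse function on $S^2\times S^3$, the degrees are $5-4n$, $3-4n$, $2-4n$ and $-4n$. None of them is $0$.

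In both cases, the orbits of $H_i$ in $\{\gamma_i=0\}$ are the inside orbits and those from convex levels. Exactly $l$ of them have degree $j$. So (3) follows from Lemma \ref{l:raise}.
\end{proof}

\begin{corollary}\label{c:Y}
The set $Y'=\{|\Phi-R_0/2|\le R_0/8\}$ is heavy.
\end{corollary}

\begin{proof}
Use the collar $\{R_0/16\le|\Phi-R_0/2|\le R_0/8\}$ and $k=0$. Let $H_0$ be a $C^2$-small Morse function of the required form with a single local minimum $m$, lying on the inside. Then $m$ spans $CF^0(H_0)$, so it is a cocycle and lifts a non-zero multiple of $1$.

By Lemma \ref{l:collar}(2), the image of $m$ in $CF(H_i)$ has valuation $0$. By (4) we have $CF^{-1}(H_i)=0$, so this image is the only degree $0$ cocycle in its class. Hence $c(1;H_i)=c(1;H_0)$ for all $i$. Every $H$ that is non-positive on $Y'$ satisfies $H\le H_i+1$ for large $i$. So $c(1;\chi_{Y'})<\infty$, and Lemma \ref{l:heavy} applies.
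\end{proof}

\subsection{An approximation property}

Fix numbers $0<2r<r'<R<R_0/4$, with $\{|p|\le2r\}$ in the interior of the Weinstein neighborhood. Put
$$V=\{|\Phi|\le R\},\qquad W=\{|p|\le r\},\qquad W_\pm=\{r'\le\pm\Phi\le R\}.$$
For a compact set $X$ and a function $F$, let $S_\lambda(X,F)$ be the direct limit of the groups $HF_\lambda(H)$ over all non-degenerate $H$ with $H<F$ on $X$. There are natural maps for shrinking $X$ and for increasing $F$. The map $S_\lambda(X,F-\lambda)\to S_\lambda(X,F)$ is zero.

\begin{proposition}\label{p:runge}
Let $k\in\ZZ$ and $\lambda>0$. Let $H_*<-2|k|r-1$ be a non-degenerate Hamiltonian on $P$, and $x\in HF^0(H_*)$. Then some $w\in S_\lambda(V,k\Phi)$ has the same image as $x$ in $S_\lambda(W,k\Phi)$.
\end{proposition}

\begin{proof}
We use the collars $\{R\le|\Phi|\le2R\}$ and $\{r\le|p|\le2r\}$, whose insides are $V$ and $W$. Choose a $C^2$-small Morse function $f:\{|\Phi|\le2R\}\to(-1,0)$ such that:
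\begin{itemize}
\item on each collar it equals $\nu\varrho$ up to a locally constant function, with $\nu>0$ small;
\item it has exactly two critical points in $W$, of indices $0$ and $3$;
\item it has no critical point of index $1$.
\end{itemize}
The last condition can be met by \cite[Theorem 8.1]{Mil}, since $V-W$ and $\partial W$ are connected and simply connected. Extend $k\Phi+f\circ\psi^{-kt}$ to a non-degenerate Hamiltonian $H_0$ on $P$. Its orbits in $V$ correspond to the critical points of $f$, and their degrees are the Morse indices. Let $m$ be the orbit of degree $0$ in $W$.

Apply Lemma \ref{l:collar} to the first collar, where $j=1$ and $l=0$. For large $n$, the composite $\phi:CF(H_0)\to CF(H_n)$ is divisible by $T^\lambda$ in degree $1$. Put $w_0=\phi(m)$. Then $dw_0=\phi(dm)$ vanishes modulo $T^\lambda$. As $H_n<k\Phi$ on $V$, the cochain $w_0$ defines a class in $S_\lambda(V,k\Phi)$. Its coefficient of $m$ is a unit of $\Lambda_{\ge0}$.

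Now apply Lemma \ref{l:collar} to $H_0':=H_n$ and the second collar, where $j=0$ and $l=1$. We get Hamiltonians $H_i'$ with $H_i'<k\Phi$ on $W$. They exceed $-2|k|r-1$ on $\{|p|\le2r\}$ and tend to infinity elsewhere. So $H_i'\ge H_*$ for large $i$. Continue $w_0$ and a cocycle representing $x$ to such an $H_i'$, and then on to $H'_{i'}$ with $i'\gg i$. By (3), their images $w',x'\in CF^0(H'_{i'})$ satisfy $w'\wedge x'\equiv0$ modulo $T^\lambda$. By (2), $w'$ has a unit coefficient, so it is part of a basis. Hence $x'\equiv zw'$ modulo $T^\lambda$ for some $z\in\Lambda_{\ge0}$. Take $w=zw_0$.
\end{proof}

\subsection{The example}

Let $M=P\times\TT^2$, where $\TT^2$ has coordinates $(\theta,\sigma)$ and form $d\theta\wedge d\sigma$. We write $d\theta$ also for its cohomology class. Fix disjoint non-empty open intervals $I_1,I_2\subset S^1$, and define compact sets
$$K_\pm=\{(y,\theta,\sigma)\in V\times\TT^2\mid y\in W_\pm\text{ if }\theta\in I_1,\ \text{and }y\in W\text{ if }\theta\in I_2\}.$$

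We use the K\"unneth isomorphism $CF(H\oplus h)=CF(H)\otimes CF(h)$, which on cohomology is compatible with continuation and PSS maps. We also use the formula $c(a\otimes b;H\oplus h)=c(a;H)+c(b;h)$; see \cite[Section 5]{EP09}. For a function $h$ of $\theta$ alone we have
\begin{equation}\label{eq:torus}
c(d\theta;h)=\max h.
\end{equation}
Indeed, all contractible orbits of $sh$ are constant. So $c(d\theta;sh)/s$ is a critical value of $h$, and by continuity it is independent of $s>0$. For small $s$ it equals $\max h$ by Morse theory.

\begin{proposition}\label{p:infinite}
For both signs, $c(d\theta;\chi_{K_\pm})=\infty$.
\end{proposition}

\begin{proof}
Take $k\in\ZZ$ with $\pm k<0$, and put $C=|k|R$ and $\lambda=|k|(R+r')$. Then $k\Phi\le C$ on $V$, and $k\Phi\le C-\lambda$ on $W_\pm$. Choose a non-degenerate $H_*$ with values in $(-2|k|r-2,-2|k|r-1)$, and a lift $x\in HF^0(H_*)$ of $T^{2|k|r+2}\cdot1$. Let $w$ be given by Proposition \ref{p:runge}. In $S_\lambda(V,C)$ we have
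$$x=w+(x-w),$$
where $w$ vanishes in $S_\lambda(W_\pm,C)$ and $x-w$ vanishes in $S_\lambda(W,C)$.

Let $h_0:\TT^2\to(0,1)$ be a $C^2$-small perfect Morse function. Then $HF(h_0)$ is torsion free, so $d\theta$ has a unique lift $\vartheta\in HF(h_0)$. Tensoring with $\vartheta$ gives a map $S_\lambda(V,C)\to S_\lambda(K_\pm,C+1)$. We claim that it kills both summands of $x$.

Let $(v,X,I)$ be $(w,W_\pm,I_1)$ or $(x-w,W,I_2)$. Represent $v$ in $HF_\lambda(H)$, with $H<C$ on $V$. It vanishes in $HF_\lambda(H')$ for some $H'\ge H$ with $H'<C$ on $X$. By \eqref{eq:torus} there is a non-degenerate $h\le h_0$ with $c(d\theta;h)>0$ and with $h<C-\max H'$ for $\theta\notin I$. Let $\vartheta'\in HF(h)$ be a lift of $d\theta$. By uniqueness it continues to $\vartheta$. The three Hamiltonians $H\oplus h_0$, $H\oplus h$ and $H'\oplus h$ are all less than $C+1$ on $K_\pm$. The class $v\otimes\vartheta'\in HF_\lambda(H\oplus h)$ continues to $v\otimes\vartheta$ for the first of them, and to $0$ for the third. This proves the claim.

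So $x\otimes\vartheta$ becomes divisible by $T^\lambda$ in $HF(G)$ for some $G$ with $G<C+1$ on $K_\pm$. This class is a lift of $T^{2|k|r+2}d\theta$. Hence
$$c(d\theta;\chi_{K_\pm})\ge c(d\theta;G)-C-1\ge\lambda-2|k|r-C-3=|k|(r'-2r)-3.$$
Now let $|k|\to\infty$.
\end{proof}

\begin{proposition}\label{p:nonzero}
For at least one of the two signs, $d\theta\notin\tau(M-K_\pm)$.
\end{proposition}

\begin{proof}
Suppose that $d\theta$ lies in both ideals. We work in $P\times\TT^2\times\TT^2$, with coordinates $(y,\theta,\sigma,\theta',\sigma')$. Let $U_+$ be the preimage of $M-K_+$ under $(y,\theta,\sigma)$, and $U_-$ the preimage of $M-K_-$ under $(y,\theta',\sigma')$.

By Theorem \ref{t:tau} and Proposition \ref{p:vanish}, a class lies in $\tau(U)$, for $U$ open, exactly when it is carried by a compact subset of $U$. By Lemma \ref{l:dual} and the K\"unneth formula, this property passes to products with a closed manifold. So $d\theta\in\tau(U_+)$ and $d\theta'\in\tau(U_-)$. In the same way, \eqref{eq:torus} gives $d\theta\in\tau(\{\theta\in I_2\})$ and $d\theta'\in\tau(\{\theta'\in I_2\})$.

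Let $q$ be a smooth cutoff of $|p|^2$ on $P$, constant outside the Weinstein neighborhood, with $W=\{q\le r^2\}$. The sets $U_\pm$ are preimages of open sets under the involutive map $(\Phi,q,\theta,\theta')$. So $\xi:=d\theta*d\theta'$ lies in $\tau(U_+\cap U_-)$ by Theorem \ref{t:DGPZ}. The set $U_+\cap U_-$ is the disjoint union of the open sets
$$O_1=\{|\Phi|<r',\ \theta\in I_1,\ \theta'\in I_1\},\qquad O_2=U_+\cap U_-\cap\{|\Phi|>R\text{ or }\theta\in I_2\text{ or }\theta'\in I_2\}.$$
Here $O_1$ is disjoint from $Y'\times\TT^4$, and $O_2$ is disjoint from $L\times\TT^4$. By additivity, $\xi=\xi_1+\xi_2$ with $\xi_i\in\tau(O_i)$.

The set $O_1$ is disjoint from $\{\theta\in I_2\}$ and from $\{\theta'\in I_2\}$. So $\xi_1*d\theta=\xi_1*d\theta'=0$. The quantum cohomology of the product is $QH(P;\Lambda)\otimes H^*(\TT^4)$, and it follows that $\xi_1=u*\xi$ for some class $u$. Since $c_1=0$, the quantum product preserves the $\ZZ$-grading, and $u$ is a scalar plus a nilpotent element. Therefore $u$ or $1-u$ is invertible, and $\xi$ lies in $\tau(O_1)$ or in $\tau(O_2)$.

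Thus $PSS_{X\times\TT^4}(\xi)=0$ for $X=Y'$ or for $X=L$. By Lemma \ref{l:divisible}, $c(\xi;\chi_{X\times\TT^4})=\infty$. By monotonicity this supremum can be computed with functions on $P$, so the K\"unneth formula gives $c(1;\chi_X)=\infty$. This is impossible, because $L$ is heavy and so is $Y'$ (Corollary \ref{c:Y}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:counter}]
Fix a sign as in Proposition \ref{p:nonzero}, and put $a=d\theta$. Increase $r$ and $R$ slightly, decrease $r'$ slightly, and shrink $I_1$ and $I_2$ at both ends. This replaces $K_\pm$ by a set $K$ of the same form, which is a neighborhood of $K_\pm$. Doing it again gives a neighborhood $K'$ of $K$. Since $a\notin\tau(M-K_\pm)$, we have $PSS_K(a)\neq0$. Proposition \ref{p:infinite}, applied to $K'$, gives $c(a;\chi_{K'})=\infty$.

By Theorem \ref{t:tau}, $a$ lies in $\tau(K)^\perp$. It does not lie in $\tau(M-K)$, which is contained in $\ker PSS_K$. Finally, $c(a;\chi_K)=\infty$, so the maps $\kappa_H$ give representatives of $PSS_K(a)$ of arbitrarily large valuation. Hence this class vanishes in reduced symplectic cohomology.
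\end{proof}

\end{document}
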